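\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\begin{document}
\title{Multiplicative functions that are usually zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:\mathbb N\to\{-1,0,1\}$ be a multiplicative function that vanishes at almost all integers, but is non-zero on a set of primes of positive density. We determine the joint distribution of the signs of its consecutive non-zero values and of the gaps between them. At almost all scales, these are all independent and the gaps are exponential.

As a first application, we obtain the logarithmically averaged Chowla conjecture, to all orders, for the sequence of non-zero values of any such function with $\sum_{f(p)=-1}1/p=\infty$. For example, all sign patterns are equally frequent among the non-zero coefficients of an elliptic curve with complex multiplication.

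Secondly, we show that the norms of the ideals of any number field other than $\mathbb Q$ have Poisson spacings at almost all scales.
\end{abstract}

\maketitle

\section{Introduction}

Two conjectures describe the expected local randomness of multiplicatively defined sequences. The first is Chowla's conjecture, which predicts that consecutive values of the Liouville function $\lambda$ behave like independent signs. With logarithmic averaging, Tao \cite{tao} proved it for two-point correlations, and Tao and Ter\"av\"ainen \cite{tt} for correlations of odd order. The second predicts that a sifted set of density zero looks like a Poisson process at the scale of its mean gap. Gallagher \cite{gal} deduced this for the primes from the Hardy--Littlewood conjectures.

Both questions arise for a multiplicative function that is usually zero, such as the sign of the coefficients of a lacunary newform, or the restriction of $\lambda$ to the norms from a number field. Are its consecutive non-zero values independent, and is its support locally Poisson? We answer both questions at almost all scales.

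Call a multiplicative function $f:\mathbb N\to\{-1,0,1\}$ \emph{sparse} if, for some $\kappa\in(0,1]$,
\begin{equation}\label{sparse}
\#\{p\le x: f(p)\ne0\}\sim\frac{\kappa x}{\log x}
\qquad\text{and}\qquad \sum_{f(p)=0}\frac1p=\infty .
\end{equation}
Let $\mc N=\{n_1<n_2<\cdots\}$ be its support, $N(x)$ the counting function of $\mc N$, and $\ell(x)=x/N(x)$ the mean gap. By Wirsing's theorems (Lemma \ref{wirsing}), $\ell(x)\to\infty$ and $f$ has a mean value on $\mc N$, namely
\[
\mu_f=\prod_p\frac{\sum_{j\ge0}f(p^j)p^{-j}}{\sum_{j\ge0}|f(p^j)|p^{-j}}.
\]

\begin{theorem}[Signs and gaps]\label{main}
Let $f$ be sparse. There is a set $\mc X\subset[1,\infty)$ of logarithmic density $1$ with the following property. Fix $k\ge0$, signs $\sigma_0,\dots,\sigma_k$ and $s_1,\dots,s_k\in(0,\infty]$. Among the $i$ with $X<n_i\le2X$, the proportion for which
\[
f(n_{i+j})=\sigma_j\quad(0\le j\le k),\qquad
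n_{i+j}-n_{i+j-1}\le s_j\ell(X)\quad(1\le j\le k)
\]
tends to
\[
\prod_{j=0}^k\frac{1+\sigma_j\mu_f}2\prod_{j=1}^k(1-e^{-s_j})
\]
as $X\to\infty$ in $\mc X$.
\end{theorem}

Nothing is assumed about the distribution of $f(p)$ in arithmetic progressions, and the set where $f(p)\neq 0$ need not have any algebraic structure. Ignoring the gaps, we obtain the following.

\begin{cor}[Chowla's conjecture along the support]\label{chowla}
Let $f$ be sparse, with $\sum_{f(p)=-1}1/p=\infty$. For any $k\ge1$ and distinct integers $h_1,\dots,h_k\ge0$,
\[
\sum_{i\le I}\frac{f(n_{i+h_1})\cdots f(n_{i+h_k})}{i}=o(\log I).
\]
Equivalently, each sign pattern of length $k$ has logarithmic density $2^{-k}$ in the sequence $(f(n_i))_{i\ge1}$. This applies in particular to the signs of the non-zero coefficients of $L(s,E)$, for any elliptic curve $E/\mathbb Q$ with complex multiplication.
\end{cor}

Matom\"aki and Radziwi{\l}{\l} \cite{mr1,mr2} developed methods that give a positive proportion of sign changes in sequences of this kind. The case $k=2$ identifies the proportion as $1/2$ in logarithmic density.

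\begin{cor}[Norms of ideals]\label{norms}
Let $F\ne\mathbb Q$ be a number field, and let $n_1<n_2<\cdots$ be the norms of its non-zero integral ideals. Then Theorem \ref{main} holds for this sequence with $f(n_i)=\lambda(n_i)$ and $\mu_f=0$. Moreover, for $0<\beta<3/2$,
\[
\sum_{X<n_i\le2X}(n_{i+1}-n_i)^\beta\sim\Gamma(1+\beta)X\ell(X)^{\beta-1}
\qquad(X\to\infty,\ X\in\mc X).
\]
\end{cor}

The order of magnitude of these moments was found by Hooley \cite{hooley} for $F=\mathbb Q(i)$, and in \cite{mr2} in general. The closest earlier work on the spacing law is that of Freiberg, Kurlberg and Rosenzweig \cite{fkr}, who derived it for $\mathbb Q(i)$ from a $k$-tuple conjecture. For general multiplicative sets, \cite{mr2} gives asymptotics in almost all intervals of length $L\ell(X)$ with $L\to\infty$; see also Goudout \cite{goudout}. Theorem \ref{main} concerns bounded $L$, where the fluctuations are as large as the mean. We deduce it from a formula for correlations of all orders. Here and below, $\sum^*$ is a sum over distinct integers, and $\mu_{|f|}=1$.

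\begin{theorem}\label{corr}
Let $f$ be sparse. There is a set $\mc X$ of logarithmic density $1$ such that, for all $k\ge1$, all $g_1,\dots,g_k\in\{f,|f|\}$ and all bounded intervals $J_1,\dots,J_k\subset(0,\infty)$,
\[
\frac1X\int_X^{2X}\sideset{}{^*}\sum_{m_1,\dots,m_k}\prod_{i=1}^kg_i(m_i)1_{J_i}\Big(\frac{m_i-x}{\ell(X)}\Big)\,dx
\longrightarrow\prod_{i=1}^k\mu_{g_i}|J_i|
\]
as $X\to\infty$ in $\mc X$.
\end{theorem}

\begin{remark}
We expect both theorems to hold without an exceptional set of scales, but we do not prove this. See Section \ref{examples}.
\end{remark}

\subsection{Proof ideas}
In view of \cite{mr2}, it is enough to show that a correlation vanishes when the test function of $m_1$ is a Haar function. As in \cite{tao}, we dilate the tuple $(m_1,\dots,m_k)$ by many integers $d$, so that a single integer $n=dm_1$ belongs to many dilated tuples. Composite multipliers were used for this purpose by Pilatte \cite{pilatte}, following Helfgott and Radziwi{\l}{\l} \cite{hr}. Those works continue with an entropy decrement or a spectral estimate. We use instead an upper bound sieve for very long tuples, together with three observations.

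Our multipliers are $d=pb$, where $b$ has many prime factors below $z$ and $p$ is a prime of size $z^{O(1)}$. Let $D_p(n)$ be the average over $b$ of the contribution of the tuples through $n$.
\begin{itemize}
\item The multipliers $b$ are spread over about $\log z$ dyadic scales. Hence $D_p$ is a martingale in the position of $n$, and is large only on a set of relative measure $z^{-c}$.
\item This set depends on $f$, but it can be reconstructed from a small random sample of $\mc N$. There are therefore few possibilities for it. This is the fingerprint idea of the container method \cite{kw,bms,st}.
\item If $n$ has $t$ available primes $p$, the saving $z^{-c}$ is raised to a power proportional to $t$. For large $t$, it beats the loss in the sieve. Such $n$ are rare for a given $z$, but almost every element of $\mc N$ is of this type for some $z$.
\end{itemize}

\subsection{Notation}
The sparse function $f$ is fixed throughout, and $\mc P=\{p:f(p)\ne0\}$. The letters $p,q$ denote primes. For a set $\mc R$ of primes, the \emph{$\mc R$-part} of $n$ is its largest divisor composed of primes in $\mc R$.

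Dyadic intervals have the form $(m2^j,(m+1)2^j]$ with $m,j\in\mathbb Z$. The Haar function $h_I$ equals $1$ on the left half of the dyadic interval $I$, $-1$ on the right half, and $0$ elsewhere. For a bounded function $T$, put
\[
\|T\|=\limsup_{Y\to\infty}\frac1{\log Y}\int_1^Y|T(X)|\frac{dX}X .
\]

\section{Proof of Theorem \ref{corr}}

\subsection{Mean values}
We quote two results. The first consists of Wirsing's theorems \cite{wirsing} for non-negative and for real multiplicative functions.

\begin{lemma}[Wirsing]\label{wirsing}
Let $g:\mathbb N\to\{-1,0,1\}$ be multiplicative, with $\sum_{p\le x}|g(p)|\sim\kappa x/\log x$ and $\kappa>0$. Then, for a constant $c_\kappa>0$,
\[
\sum_{n\le x}|g(n)|\sim\frac{c_\kappa x}{\log x}\prod_{p\le x}\sum_{j\ge0}\frac{|g(p^j)|}{p^j},
\qquad \sum_{n\le x}g(n)=(\mu_g+o(1))\sum_{n\le x}|g(n)|.
\]
\end{lemma}

Put $\delta(x)=\prod_{p\le x,\,p\notin\mc P}(1-1/p)$. The lemma shows that $\ell(x)\delta(x)$ has a positive limit. Thus $\ell(x)\to\infty$, $\ell(x)\ll\log x$, and $\ell(ax)\sim\ell(x)$ for fixed $a>0$.

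Let $\mc R\subset\mc P$ be finite, and apply the lemma with $f$ restricted to the integers coprime to $\mc R$. It follows that the $\mc R$-part of a random element of $\mc N\cap[1,x]$ has a limiting distribution, in which
\begin{equation}\label{local}
\text{the exponents of the $q\in\mc R$ are independent, with }\PP(q^j\,\|\,n)\propto|f(q^j)|q^{-j}.
\end{equation}

\begin{lemma}[{Matom\"aki--Radziwi{\l}{\l} \cite[Corollaries 1.1 and 1.2]{mr2}}]\label{MR}
Let $\mc N$ have a multiplicative indicator function, and suppose that for some $\alpha>0$ and all $2\le v\le y$,
\[
\sum_{v<p\le y,\ p\in\mc N}\frac1p\ge\alpha\sum_{v<p\le y}\frac1p-O\Big(\frac1{\log v}\Big).
\]
\begin{enumerate}
\item[(i)] Let $g:\mathbb N\to[-1,1]$ be multiplicative and $0<\varepsilon<1/1000$. There is $c=c(\alpha,\varepsilon)>0$ such that, for $2\le h\le X$,
\[
\bigg|\frac1h\sum_{\substack{x<n\le x+h/\delta(X)\\ n\in\mc N}}g(n)-\frac1{X\delta(X)}\sum_{\substack{X<n\le2X\\ n\in\mc N}}g(n)\bigg|<\varepsilon
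\]
for all but $O(Xh^{-c})$ integers $x\in[X,2X]$.
\item[(ii)] For $1\le\beta<3/2$, we have $\sum_{n_i\le X}(n_{i+1}-n_i)^\beta\ll X\delta(X)^{1-\beta}$.
\end{enumerate}
\end{lemma}

For our set $\mc N$, the hypothesis follows from \eqref{sparse} by partial summation.

\subsection{An upper bound for long tuples}
Let $W$ be a modulus composed of primes in $\mc P$. A \emph{box set} is a finite union $\mc D$ of sets $J\times\{a\}\subset\mathbb R\times\mathbb Z/W\mathbb Z$, with $J$ a bounded interval. We write $|\mc D|$ for its measure, giving $\mathbb Z/W\mathbb Z$ total mass $1$. With $x$ uniformly distributed in $[X,2X]$, we say that $n$ \emph{lies in} $\mc D$ if
\[
\big((n-x)/\ell(X),\ n\bmod W\big)\in\mc D .
\]

\begin{lemma}[Sieve bound]\label{sieve}
There is a constant $C$, depending only on $f$, such that for all $M$, $W$ and box sets $\mc D_1,\dots,\mc D_M$,
\[
\limsup_{X\to\infty}\E\,\#\{\text{distinct }m_1,\dots,m_M\in\mc N: m_i\text{ lies in }\mc D_i\}\le(CM)^M\prod_{i=1}^M|\mc D_i| .
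\]
\end{lemma}

\begin{proof}
We may assume that $\mc D_i=J_i\times\{a_i\}$ with $|J_i|>0$. Write $m_i=y+h_i$ with $y=\lfloor x\rfloor$, and put $\ell=\ell(X)$. Then $h_i=O(\ell)$ ranges over an interval of $(1+o(1))\ell|J_i|$ integers.

Fix $v$, large in terms of $M$, and let $W_1=W\prod_{p\le v,\,p\notin\mc P}p^2$. No prime outside $\mc P$ divides an element of $\mc N$ exactly once. Hence, once $y\bmod W_1$ is fixed, each $h_i$ is confined to a proportion
\[
\frac1W\prod_{p\le v,\,p\notin\mc P}\Big(1-\frac1p+\frac1{p^2}\Big)\ll\frac{\delta(v)}W
\]
of the classes modulo $W_1$.

Fix distinct $h_i$, and put $\Delta=\prod_{i<j}(h_i-h_j)$, $D=X^{1/10}$ and $z_1=D^{1/(3M)}$. Each prime $p\notin\mc P$ with $v<p\le z_1$ and $p\nmid\Delta$ excludes a proportion $g(p)=M(p-1)/p^2$ of the classes $y\bmod p^2$. By Selberg's sieve, the proportion of $y$ in our class that survive is at most $1/G+O(W_1D^6/X)$. Here $G$ is the sum of $\prod_{p\mid e}g(p)/(1-g(p))$ over the squarefree $e\le D$ composed of these primes.

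Choose $e$ at random by including each $p$ independently with probability $g(p)$. Then $G\prod_p(1-g(p))=\PP(e\le D)$. This is at least $1/2$, because $\E\log e\le M\log z_1+O(M)\le\frac12\log D$. Therefore
\[
\frac1G\ll\Big(\frac{\delta(z_1)}{\delta(v)}\Big)^M\Psi,\qquad
\Psi=\exp\Big(M\sum_{p\mid\Delta,\ p>v}\frac1p\Big).
\]

We claim that $\Psi$ has mean at most $2$ when the $h_i$ range over fixed classes modulo $W_1$ (with $\Psi=0$ if $\Delta=0$). By H\"older's inequality over the pairs $i<j$, it suffices to average $\prod_{p\mid h,\,p>v}(1+2M^3/p)$ over the non-zero $h=O(\ell)$ in a progression modulo $W_1$ with $\gg\ell$ terms. This average is at most
\[
\sum_{e}\frac{(2M^3)^{\omega(e)}}e\Big(\frac1e+O\Big(\frac1\ell\Big)\Big)=1+O_M(1/v)+o(1),
\]
where $e=O(\ell)$ is squarefree with all prime factors above $v$. We have used here that $\ell\to\infty$.

The lemma follows, since $\ell\,\delta(z_1)\ll\log X/\log z_1=30M$.
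\end{proof}

\subsection{Reduction to a Haar function}
Fix $g_1,\dots,g_k\in\{f,|f|\}$, and for step functions $w_1,\dots,w_k$ let
\begin{equation}\label{defT}
T(X)=T(X;w_1,\dots,w_k)=\frac1X\int_X^{2X}\sideset{}{^*}\sum_{m_1,\dots,m_k}\prod_{i=1}^kg_i(m_i)w_i\Big(\frac{m_i-x}{\ell(X)}\Big)dx .
\end{equation}
This is bounded, by Lemma \ref{sieve}. For a power of two $L\ge1$, let $\mc W_L$ be the set of functions $w:\mathbb R\to[-1,1]$ that are supported on $(0,L]$ and constant on the dyadic intervals of length $1/L$.

\begin{prop}\label{haar}
If $w_1,\dots,w_k\in\mc W_L$ and $w_1$ is a Haar function, then $\|T\|=0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{corr}, assuming Proposition \ref{haar}]
Suppose first that the $J_i$ are dyadic, and let $L$ be a large power of two. Each function $1_{J_i}-|J_i|L^{-1}1_{(0,L]}$ is a linear combination of Haar functions in $\mc W_L$. Replacing the test functions one at a time, and using the symmetry in the indices, we get
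\[
\Big\|T(\,\cdot\,;1_{J_1},\dots,1_{J_k})-\prod_i|J_i|\cdot L^{-k}T(\,\cdot\,;1_{(0,L]},\dots,1_{(0,L]})\Big\|=0 .
\]
Let $A_i=L^{-1}\sum_{x<m\le x+L\ell(X)}g_i(m)$. By Lemma \ref{sieve}, every fixed moment of $A_i$ is bounded as $X\to\infty$, uniformly in $L$, and
\[
L^{-k}T(X;1_{(0,L]},\dots,1_{(0,L]})=\E\,A_1\cdots A_k+O(1/L).
\]
By Lemmas \ref{wirsing} and \ref{MR}(i), $A_i\to\mu_{g_i}$ in probability when $X\to\infty$ and then $L\to\infty$. Hence
\[
\Big\|T(\,\cdot\,;1_{J_1},\dots,1_{J_k})-\prod_i\mu_{g_i}|J_i|\Big\|=0 .
\]

Enumerate these countably many differences as $R_1,R_2,\dots$. The function $\sum_j2^{-j}\min(1,|R_j|)$ has logarithmic mean zero, so it tends to zero along a set $\mc X$ of logarithmic density $1$. General intervals are approximated by finite unions of dyadic ones, using Lemma \ref{sieve}.
\end{proof}

\subsection{Reduction to integers with many prime factors of comparable size}
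For the rest of the proof, implied constants may depend on $f,k,L$, but not on the parameters $\eta,B,t,z$ introduced below. Given $B,t,z$, put
\[
P=z^{2B+1},\qquad\mc T=\mc P\cap(P,P^2],\qquad\xi=\kappa\log2,\qquad\gamma=e^{-\xi}\xi^t/t! .
\]
As $z\to\infty$, we have $\sum_{p\in\mc T}1/p\to\xi<1$. Let $E_z$ be the set of integers whose $\mc T$-part is a product of exactly $t$ distinct primes. Its density tends to $\gamma$. By \eqref{local}, so does its relative density $\gamma_z$ in $\mc N$. Let $T_z$ be \eqref{defT} with the extra condition $m_1\in E_z$.

\begin{prop}\label{key}
Let the $w_i$ be as in Proposition \ref{haar}, and let $0<\eta<1/100$. There are $B$ and $t$ such that $\|T_z\|\ll\eta^{1/2}\gamma$ for all sufficiently large $z$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{haar}, assuming Proposition \ref{key}]
Take $R$ large values of $z$ for which the sets $\mc T$ are disjoint, and let $\Theta=R^{-1}\sum_z\gamma_z^{-1}1_{E_z}$. By \eqref{local}, the mean of $(\Theta-1)^2$ on $\mc N$ is $O(1/(R\gamma))$. The number of elements of $\mc N$ in $(x,x+L\ell(X)]$ has bounded moments, so the Cauchy--Schwarz inequality gives
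\[
\limsup_{X\to\infty}\Big|T(X)-\frac1R\sum_z\frac{T_z(X)}{\gamma_z}\Big|\ll(R\gamma)^{-1/2}.
\]
Thus $\|T\|\ll\eta^{1/2}+(R\gamma)^{-1/2}$. Let $R\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Proof of Proposition \ref{key}}

The parameters are chosen in the order $\eta,B,t,z$, and the scale $Y$ then tends to infinity. Every estimate involving $Y$ is to be read after taking $\limsup_{Y\to\infty}$. The notation $o(1)$ refers to $z\to\infty$ with $\eta,B,t$ fixed.

\subsection{The multipliers}
Let $r=e^{20k/\kappa}$ and $\mc Q=\mc P\cap(\exp\sqrt{\log z},z]$, and put
\[
\Lambda=\sum_{q\in\mc Q}\frac1q\sim\frac\kappa2\log\log z,\qquad
\rho=\prod_{q\in\mc Q}\Big(1-\frac1q\Big),\qquad Z=\prod_{q\in\mc Q}\Big(1+\frac rq\Big).
\]
The letters $a,b,s$ denote integers composed of primes in $\mc Q$. The integers with $\mc Q$-part $s$ have density $\rho/s$. Define
\begin{align*}
\mc S&=\{s\le z^B\text{ squarefree}:|\omega(s)-\Lambda|\le\Lambda^{2/3}\},\\
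\mc B&=\{b\le z^B\text{ squarefree}:|\omega(b)-r\Lambda|\le\Lambda^{2/3}\},\\
\mc A&=\{a\le z^{2B}\text{ squarefree}:|\omega(a)-(r+1)\Lambda|\le2\Lambda^{2/3}\}.
\end{align*}
For squarefree $a$, let $\pi_a(b)=r^{\omega(b)}(1+r)^{-\omega(a)}$. This is a probability measure on the divisors $b$ of $a$. Call $(b,s)\in\mc B\times\mc S$ \emph{spread} if $b$ and $s$ are coprime and
\begin{equation}\label{spread}
\pi_{bs}\{b':b/2<b'<2b\}\le B/\log z .
\end{equation}
The next lemma is in the spirit of the work of Maier and Tenenbaum \cite{mt} on the distribution of divisors.

\begin{lemma}[Most pairs are spread]\label{lemspread}
Choose independently a squarefree $b$ with probability $r^{\omega(b)}/(Zb)$, and $s$ with probability $\rho/s$. There is $B=B(\eta)\ge3$ such that, for all large $z$, the pair $(b,s)$ is spread with probability at least $1-\eta$.
\end{lemma}

\begin{proof}
With probability $1-o(1)$, the integer $s$ is squarefree and coprime to $b$. The conditions on $\omega$ hold with probability $1-o(1)$ by Chebyshev's inequality. Since $\E\log(bs)\ll\log z$, the size conditions fail with probability $O(1/B)$. It remains to treat \eqref{spread}.

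Fix a squarefree $s$. Form $s_1$ by keeping each prime factor of $s$ with probability $r/(1+r)$, and form $b_1$ by keeping each prime factor of $b$ with probability $1/(1+r)$. If $b$ is coprime to $s$, then $bs_1/b_1$ has law $\pi_{bs}$. The expectation over such $b$ of the left side of \eqref{spread} is therefore at most $\PP(s_1/2<b_1<2s_1)$.

The integer $b_1$ is independent of $s_1$, and contains each $q$ independently with probability at most $1/q$. Using $\log b_1=\sum_{q\mid b_1}\log q$ and Chebyshev's estimate for primes, we get for $v\ge4$ that
\[
\log(v/2)\,\PP(v/2<b_1<2v)\le2\,\E\sum_{v/2<qb_1<2v}\frac{\log q}q\ll1 .
\]
Let $i_0=\lfloor\frac12\log\log z\rfloor$, and let $N_i$ be the number of prime factors of $s$ exceeding $z^{e^{-i}}$. The probability that $s_1$ contains none of these is $(1+r)^{-N_i}$. Since $e^{2i_0}\asymp\log z$, it follows that
\[
\PP(s_1/2<b_1<2s_1)\ll\E\frac1{\log(2s_1)}\ll\frac{H(s)}{\log z},
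\qquad H(s)=\sum_{i=0}^{i_0}e^{2i}(1+r)^{-N_i}.
\]

Now let $s$ be random. By \eqref{sparse}, $\E\,2^{-N_i}\le e^{-\kappa i/4}$ for $i\le i_0$. With $\beta=\log2/\log(1+r)\le\kappa/16$, we obtain
\[
\E H(s)^\beta\le\sum_{i\ge0}e^{2\beta i-\kappa i/4}\ll1 .
\]
Two applications of Markov's inequality complete the proof.
\end{proof}

We fix this $B$, and set
\begin{equation}\label{params}
V=\frac{B+1}{\eta^2},\qquad c=\frac{\eta^2}{4V},\qquad t=\Big\lceil\frac{6B+2}{c\eta^2}\Big\rceil,\qquad\theta=\frac1{\log z}.
\end{equation}
Lemma \ref{sieve} will always be used with $W=\prod_{q\in\mc Q\cup\mc T}q^2$.

\subsection{Dilation to a common interval}
Let $\varepsilon=\eta^{1/2}$. A \emph{multiplier} is an integer $d=pb$, with $p\in\mc T$ and $b\in\mc B$, such that $d\le2^j<(1+\varepsilon)d$ for some integer $j=j(d)$. Give it the weight
\[
\alpha_d=\frac{r^{\omega(b)}}{Z2^{j(d)}}\asymp\frac{r^{\omega(b)}}{Zb}\cdot\frac1p .
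\]
For each $b$, the sum of $1/p$ over the admissible $p$ is $\asymp\varepsilon$, by \eqref{sparse}. Hence $\sum_d\alpha_d\asymp\varepsilon$. It suffices to prove that
\begin{equation}\label{goal}
\sum_d\alpha_d|T_z(Y/d)|\ll\eta\gamma,
\end{equation}
since averaging logarithmically over $Y$ then gives $\varepsilon\|T_z\|\ll\eta\gamma$.

We modify $T_z(Y/d)$ in two ways. First, we replace the unit $\ell(Y/d)$ by $\ell(Y)2^{j(d)}/d$. This affects only the tuples in which some rescaled point is within $O(\varepsilon)$ of a jump of its test function. By Lemma \ref{sieve}, the change is $O(\varepsilon\gamma)$.

Secondly, let $s_i$ be the $\mc Q$-part of $m_i$. We keep only the tuples for which
\begin{equation}\label{keep}
p\nmid m_1\cdots m_k,\qquad(b,s_1)\text{ is spread},\qquad s_i\in\mc S\text{ and }\gcd(s_i,bs_1)=1\ \ (i\ge2).
\end{equation}
These conditions, and the condition $m_1\in E_z$, depend only on the $m_i$ modulo $W$. By Lemmas \ref{sieve} and \ref{lemspread}, the discarded tuples contribute $O(\eta\gamma)+o(1)$ to \eqref{goal}. Calling the modified quantity $T'_d$, we are left to bound $\sum_d\alpha_d|T'_d|$.

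Let $U$ be the power of two in $[z^{6B},2z^{6B})$. Let $y$ be uniform in $[Y,2Y]$, and put $u(n)=(n-y)/\ell(Y)$. For each $j$, split $(0,U]$ into \emph{blocks} $(v,v+2^jL]$. For $j=j(d)$, we may compute $T'_d$ with $x=(y+v\ell(Y))/d$, with an error $O_z(\ell(Y)^{k+1}/Y)$. The argument of $w_i$ is then $(u(dm_i)-v)/2^j$. We average over the $U/(2^jL)$ blocks and group the terms according to $n=dm_1$.

To describe the result, call $n\in\mc N$ \emph{special} if $0<u(n)\le U$, its $\mc Q$-part $a(n)$ lies in $\mc A$, and its $\mc T$-part is a product of $t+1$ distinct primes. Let $u\in(0,U]$, $a\in\mc A$ and $p\in\mc T$. Sums over $b$ will run over the divisors of $a$ for which $(b,a/b)$ is spread and $pb$ is a multiplier. For such $b$, let $j=j(pb)$, and let $(v,v+2^jL]$ be the block containing $u$. Let $\mc V_b$ be the set of $n'\in\mc N$ such that $u(n')$ is in this block, $p\,\|\,n'$, and the $\mc Q$-part of $n'$ is $bs'$ with $s'\in\mc S$ coprime to $a$. Define
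\begin{equation}\label{defD}
D_p(u,a)=\sum_b\pi_a(b)\epsilon_{pb}\,w_1\Big(\frac{u-v}{2^j}\Big)
\sideset{}{^*}\sum_{n'_2,\dots,n'_k\in\mc V_b}\ \prod_{i=2}^kg_i(n'_i)w_i\Big(\frac{u(n'_i)-v}{2^j}\Big).
\end{equation}
Here $\epsilon_d=\pm1$ is the sign of $T'_d\prod_ig_i(d)$, which does not depend on $y$. Note that
\begin{equation}\label{gcd}
\gcd(n',a)=b\qquad\text{for }n'\in\mc V_b .
\end{equation}
Thus the sets $\mc V_b$ are disjoint. As $b\ne a$, none of them contains an integer with $\mc Q$-part $a$.

Put $\psi(a)=(1+r)^{\omega(a)}/Z$, and for a function $\Phi_p(u,a)$ write
\[
\langle\Phi\rangle=\frac1U\,\E\sum_{n\text{ special}}\psi(a(n))\sum_{p\in\mc T,\ p\mid n}\Phi_p(u(n),a(n)).
\]
Under \eqref{keep} we have $g_i(m_i)=g_i(d)g_i(dm_i)$, and also $r^{\omega(b)}/Z=\psi(a)\pi_a(b)$. Therefore $\sum_d\alpha_d|T'_d|\le L\langle|D|\rangle$.

The weights satisfy
\begin{equation}\label{mass}
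\sum_{a\in\mc A}\psi(a)\frac\rho a\le\prod_{q\in\mc Q}\frac{(1+(1+r)/q)(1-1/q)}{1+r/q}\le1 .
\end{equation}
Let $Q_p(u,a)=\sum_b\pi_a(b)(1+|\mc V_b|)^{2k}$, so that $D^2\le Q$. We claim that
\begin{equation}\label{moments}
\langle1\rangle\ll\gamma,\qquad\langle Q\rangle\ll\gamma .
\end{equation}
The integers whose $\mc T$-part is a product of $t+1$ distinct primes have density $\xi\gamma/(t+1)+o(1)$, so the first bound follows from Lemma \ref{sieve} and \eqref{mass}.

For the second, fix $p$, $b$, $s=a/b$ and a block. The special integer $n$ lies in a box set of measure $O(2^j\rho\gamma/(bsp))$. The elements of $\mc V_b$ lie in a disjoint box set of measure at most $2^jL/(pb)\le2L$. Summing the bound of Lemma \ref{sieve} over the blocks gives
\[
\langle Q\rangle\ll\gamma\sum_{p\in\mc T}\frac1p\sum_{b\in\mc B}\frac{r^{\omega(b)}}{Zb}\sum_{s\in\mc S}\frac\rho s\ll\gamma .
\]

By the Cauchy--Schwarz inequality, $\langle|D|\rangle\le2\eta\langle1\rangle+\langle Q\rangle^{1/2}\langle1_{|D|>2\eta}\rangle^{1/2}$. Hence \eqref{goal} will follow from
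\begin{equation}\label{goal2}
\langle1_{|D|>2\eta}\rangle\ll\eta^2\gamma .
\end{equation}

\subsection{Passing to a random sample}
Put each integer in a \emph{sample} with probability $\theta$, independently of each other and of $y$. From now on $\E$ includes this randomness, and $\E'$ denotes expectation over the sample alone. Define $\widetilde D_p$ by restricting the $n'_i$ in \eqref{defD} to the sample and multiplying by $\theta^{1-k}$. Let $D_{p,j}$ and $\widetilde D_{p,j}$ be the parts of the two sums with $j(pb)=j$. Then $\E'\widetilde D_{p,j}=D_{p,j}$.

By \eqref{gcd}, the terms of $\widetilde D_p(u,a)$ with different $b$ are independent. For large $z$,
\[
\pi_a(b)\le(1+r)^{-\omega(a/b)}\le(1+r)^{-\Lambda/2}\le\theta^{3k}.
\]
It follows that
\[
\E'|\widetilde D_p-D_p|^2=\sum_j\E'|\widetilde D_{p,j}-D_{p,j}|^2
\le\theta^{-2k}\sum_b\pi_a(b)^2(1+|\mc V_b|)^{2k}\le\theta Q_p .
\]
By \eqref{spread}, the $b$ with a given value of $j(pb)$ have total $\pi_a$-mass at most $B\theta$. The Cauchy--Schwarz inequality thus gives $\sum_jD_{p,j}^2\le B\theta Q_p$, and so
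\[
\E'\sum_j\widetilde D_{p,j}^2\le(B+1)\theta Q_p .
\]

Define
\[
\mc L_p=\Big\{(u,a):|\widetilde D_p(u,a)|>\eta,\ \ \sum_j\widetilde D_{p,j}(u,a)^2\le V\theta\Big\},
\]
and let $1_{\mc L}$ be the indicator of $(u,a)\in\mc L_p$. By Markov's inequality, \eqref{params} and \eqref{moments}, the bound \eqref{goal2} reduces to
\begin{equation}\label{goal3}
\langle1_{\mc L}\rangle\ll\eta^2\gamma .
\end{equation}
We now show that the sets $\mc L_p$ are small and that there are few possibilities for them.

\begin{lemma}[The sets are small]\label{small}
For every $p$ and $a$, the set of $u$ with $(u,a)\in\mc L_p$ has measure at most $2Uz^{-2c}$.
\end{lemma}

\begin{proof}
This is the exponential inequality for dyadic martingales from \cite{cww}. In \eqref{defD}, the inner sum depends on $u$ only through its block, and $w_1((u-v)/2^j)$ is a Haar function supported in that block. Hence $\widetilde D_p(\cdot,a)=\sum_Ic_Ih_I$ is a finite Haar series, with square function
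\[
S^2=\sum_Ic_I^21_I=\sum_j\widetilde D_{p,j}^2 .
\]
Integrating out the finest scale first, and using $\cosh x\le e^{x^2/2}$, we see that $\exp(\tau\widetilde D_p-\tau^2S^2/2)$ has mean at most $1$ on $(0,U]$ for every real $\tau$. Taking $\tau=\pm\eta/(V\theta)$ gives the bound $2U\exp(-\eta^2/(2V\theta))=2Uz^{-2c}$.
\end{proof}

Let $\psi_0=\min_{a\in\mc A}\psi(a)$ and $K=U/\psi_0$. For large $z$ we have $K\ge z$, and
\begin{equation}\label{flat}
\max_{a\in\mc A}\psi(a)\le(1+r)^{4\Lambda^{2/3}}\psi_0=(\log z)^{o(1)}\psi_0 .
\end{equation}

\begin{lemma}[The sets are few]\label{few}
Outside an event of probability $O(\theta^{1/2})$, the family $(\mc L_p)_{p\in\mc T}$ belongs to a list of at most $z^{13B\theta^{1/2}K}$ families. The list depends on $Y$ only through the signs $\epsilon_d$.
\end{lemma}

\begin{proof}
For each sampled $n'\in\mc N$ with $0<u(n')\le U$ and $a(n')\in\mc A$, and each $p\in\mc T$ with $p\,\|\,n'$, make the record
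\[
\big(p,\ a(n'),\ \lceil u(n')\rceil,\ f(n')\big).
\]
Together with the $\epsilon_d$, the multiset of records determines all the functions $\widetilde D_{p,j}$. There are at most $2P^2z^{2B}U\le z^{13B}-1$ possible records. By Lemma \ref{sieve} and \eqref{mass}, the expected number of records made is
\[
\ll\theta U\sum_{a\in\mc A}\frac\rho a\le\theta K .
\]
So, with probability $1-O(\theta^{1/2})$, at most $\theta^{1/2}K$ records are made.
\end{proof}

Lemma \ref{small} applies to every family on the list, since its proof works for any multiset of records.

\subsection{Finishing the proof}
We prove \eqref{goal3}. Let $\Delta$ be the power of two in $(P/(2L),P/L]$. A \emph{cell} is a set $I\times\{a\}$, where $a\in\mc A$ and $I\subset(0,U]$ is a dyadic interval of length $\Delta$. Each $\mc L_p$ is a union of cells.

Put $\nu_a=\Delta\rho/a$. By the choice of $P$, we have $\nu_a\ge1$. Lemma \ref{sieve} therefore shows that the number of special $n$ with $(u(n),a(n))$ in a given cell has second moment $O(\nu_a^2)$. By the Cauchy--Schwarz inequality and \eqref{mass}, any random union $\mc F$ of cells satisfies
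\begin{equation}\label{cells}
\langle1_{\mc F}\rangle\ll t\bigg(\frac1U\,\E\sum_{I\times\{a\}\subset\mc F}\psi(a)\nu_a\bigg)^{1/2}.
\end{equation}

Call a cell \emph{exceptional} if the sum of $1/p$, over the $p\in\mc T$ for which it is contained in $\mc L_p$, exceeds $z^{-c}$. By Lemma \ref{small}, the exceptional cells with a given $a$ have total length at most $2Uz^{-c}$. By \eqref{cells} and \eqref{mass}, they contribute $O(tz^{-c/2})=o(1)$ to \eqref{goal3}.

Call a special integer $n$ \emph{bad} if its cell is not exceptional, but is contained in $\mc L_p$ for more than $\eta^2t$ of the primes $p\in\mc T$ dividing $n$. The special integers that are neither bad nor in exceptional cells contribute at most $\eta^2\langle1\rangle\ll\eta^2\gamma$. It remains to show that the bad integers contribute $o(1)$.

Fix a family $(\mc L_p)$ from the list in Lemma \ref{few}. For a given non-exceptional cell, a bad integer is divisible by more than $\eta^2t$ primes from a fixed set with reciprocal sum at most $z^{-c}$. Thus the integers that are bad for this family lie in a fixed box set $\mc D$ with
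\[
|\mc D|\le Uz^{-c\eta^2t}\le2z^{-2},
\]
by \eqref{params}. Let $M=\lceil\theta^{1/4}K\rceil$. By Lemma \ref{sieve}, the probability that at least $M$ elements of $\mc N$ lie in $\mc D$ is at most
\[
\frac{(CM|\mc D|)^M}{M!}\le(eC|\mc D|)^M\le z^{-M}.
\]
For fixed $z$ there are only finitely many choices of signs and families, so we may sum this estimate over the list. Since $z^{13B\theta^{1/2}K-M}=o(1)$, there are fewer than $M$ bad integers outside an event of probability $o(1)$.

That event contributes $o(1)$ to \eqref{goal3}: apply \eqref{cells} with $\mc F$ consisting of all cells on the event, and empty otherwise. Outside the event, \eqref{flat} shows that the bad integers contribute at most
\[
\frac{(t+1)M}U\max_{a\in\mc A}\psi(a)\ll t(\log z)^{-1/4+o(1)}=o(1).
\]
This proves \eqref{goal3}, and with it Proposition \ref{key} and Theorem \ref{corr}. \qed

\section{Proof of Theorem \ref{main}}

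Let $x$ be uniform in $[X,2X]$. Consider the points $(n-x)/\ell(X)>0$ with $n\in\mc N$, each marked with the sign $f(n)$. Since $1_{f=\sigma}=(|f|+\sigma f)/2$, Theorem \ref{corr} gives the limits along $\mc X$ of all the joint factorial moments of the numbers of points with given signs in disjoint intervals. They are the moments of two independent Poisson processes with intensities $(1\pm\mu_f)/2$. By the method of moments, our process converges in distribution to the Poisson process of intensity $1$, with independent signs of mean $\mu_f$.

Suppose first that the $s_j$ are finite. Let $\Phi$ be the number of points in $(0,1]$ that begin a pattern of signs and gaps as in the theorem. This functional depends only on the points in $(0,1+\sum s_j]$, and it is almost surely continuous for the limiting process. It is at most the number of points in $(0,1]$, so it is uniformly integrable. Hence $\E\Phi$ converges to its Poisson value, which is the product in the theorem.

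On the other hand, $\E\Phi$ is $\ell(X)/X$ times the number of patterns beginning in $(X,2X]$, up to $o(1)$. As $N(2X)-N(X)\sim X/\ell(X)$, the theorem follows for finite $s_j$. It shows in particular that the normalized gaps are tight, so we may let any of the $s_j$ tend to infinity. \qed

\begin{proof}[Proof of Corollary \ref{chowla}]
The hypothesis gives $\mu_f=0$. Fix a sign pattern of length $k$, and let $R(X)$ be the proportion of the $n_i\in(X,2X]$ at which it begins. By Theorem \ref{main}, $R$ has logarithmic mean $2^{-k}$. Each occurrence of the pattern contributes to $\int R(X)\,dX/X$ the amount
\[
\int_{n_i/2}^{n_i}\frac{dX}{X(N(2X)-N(X))}\sim\frac{\ell(n_i)}{n_i}=\frac1i .
\]
Since $\log n_i\sim\log i$, the pattern has logarithmic density $2^{-k}$. This is equivalent to the vanishing of the correlations.

If $E$ has complex multiplication, let $f(n)$ be the sign of the $n$th coefficient of $L(s,E)$. With finitely many exceptions, $f(p)=0$ exactly when $p$ is inert in the CM field. By Hecke's equidistribution theorem, $f(p)=-1$ for half of the split primes. So the corollary applies, with $\kappa=1/2$.
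\end{proof}

\begin{proof}[Proof of Corollary \ref{norms}]
The set $\mc N$ of norms has a multiplicative indicator function. An unramified prime is a norm exactly when its Frobenius class fixes an embedding of $F$. By Chebotarev's theorem these primes have a positive density $\kappa$. We have $\kappa<1$, because a transitive permutation group of degree at least $2$ contains an element without fixed points. Thus $f=\lambda1_{\mc N}$ is sparse, and $\mu_f=0$.

By Lemma \ref{MR}(ii), the $\beta$th powers of the normalized gaps are uniformly integrable for $\beta<3/2$. Their mean therefore tends to $\int_0^\infty s^\beta e^{-s}\,ds=\Gamma(1+\beta)$ along $\mc X$.
\end{proof}

\section{Examples concerning the hypotheses}\label{examples}

Neither condition in \eqref{sparse} can be dropped.

i) If $\sum_{f(p)=0}1/p<\infty$, then $\ell$ is bounded and the normalized gaps are bounded away from $0$. The signs need not be independent either. For the non-principal character modulo $3$, the non-zero values alternate. By Theorem \ref{main}, independence is restored as soon as we make this character vanish on a set of primes of density zero with divergent reciprocal sum.

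ii) The indicator function of the squares is multiplicative, with $\kappa=0$. The ratio of consecutive gaps in its support tends to $1$, so the gaps are not independent exponential variables.

Finally, the exceptional scales enter only through \eqref{goal}. The martingale in Lemma \ref{small} needs multipliers of many different sizes, so we control an average of $|T_z|$ over the scales $Y/d$ and not its value at a single scale. Removing the set $\mc X$ would require a further idea.

\end{document}
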